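\documentclass{elsarticle}
\usepackage{amsfonts,amsmath,amssymb,mathrsfs,geometry}
\def\qed{\strut\hfill $\Box$}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\def\para#1{\vskip .4\baselineskip\noindent{\bf #1}}
\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\R{\mathbb{R}}\def\T{\mathbb{T}}
\def\H{\mathcal{H}}\def\d{\mathrm{d}}\def\i{\mathrm{i}}\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\begin{document}
\begin{frontmatter}
\title{Stochastic averaging without mixing for fast-slow systems driven by fractional Brownian motion and Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fully coupled fast-slow systems whose slow component is driven by a fractional Brownian motion (fBm) with Hurst parameter $H>1/2$, with a coefficient that depends on the fast component. The fast component may be a stochastic evolution equation, a degenerate diffusion or a deterministic flow. Earlier averaging theorems for such systems require the fast motion to mix at a quantitative rate. We prove that ergodicity for almost every value of the slow variable is enough, provided that the invariant densities are regular in that variable and the initial law is absolutely continuous. This is Anosov's averaging theorem for fractional noise. For quasi-periodic fast motions passing through resonances we obtain the optimal error $\eps^{H-1/2}$, the counterpart of Neishtadt's $\sqrt\eps$. Both results follow from a decoupling inequality: integrals along the solution obey the Gaussian bounds that would hold if the solution were independent of the fBm. An example shows that unique ergodicity alone does not imply averaging.
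\end{abstract}
\end{frontmatter}

\section{Introduction}\label{se-1}
Random influences with long memory are most often modelled by fractional Brownian motion (fBm), the centered Gaussian process $B$ whose independent coordinates satisfy $\E|B^l_t-B^l_s|^2=|t-s|^{2H}$. We always take $H\in(\frac12,1)$. The increments are then positively correlated, and the paths are regular enough for Young integration.

Let $B$ be an $\R^m$-valued fBm and $W$ an independent cylindrical Brownian motion (Bm). We study the system
\begin{equation}\label{sys}
\begin{cases}
\d X^\eps_t=b(X^\eps_t,Y^\eps_t)\,\d t+g(X^\eps_t,Y^\eps_t)\,\d B_t,\\[1mm]
\d Y^\eps_t=\frac1\eps\big(AY^\eps_t+F(X^\eps_t,Y^\eps_t)\big)\d t+\frac1{\sqrt\eps}G(X^\eps_t,Y^\eps_t)\,\d W_t ,
\end{cases}
\end{equation}
where $0<\eps\le1$. The slow variable lies in $\R^d$. The fast one lies in a Hilbert space or a torus, and $G=0$ is allowed. Let $\mu^x$ be an invariant measure of the fast equation with the slow variable frozen at $x$, and write $\bar f(x)=\int f(x,y)\mu^x(\d y)$. The averaging principle is the statement that $X^\eps$ converges to the solution of
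\begin{equation}\label{ave}
\d\bar X_t=\bar b(\bar X_t)\,\d t+\bar g(\bar X_t)\,\d B_t,\qquad \bar X_0=X_0 .
\end{equation}

When $g=0$, very little is required of the fast motion. Anosov \cite{An} proved averaging, in measure over the initial data, for fast flows that preserve a smooth density and are ergodic for almost every $x$. For non-degenerate quasi-periodic flows, which meet a dense set of resonances, Neishtadt \cite{Ne} showed that the mean error is of order $\sqrt\eps$. See \cite{LM} for this theory and \cite{Kh} for diffusions.

The results with fractional noise ask for much more. Pei, Inahama and Xu \cite{PIX} proved averaging for evolution equations with a strongly dissipative fast component, when $g$ does not depend on $y$. Hairer and Li \cite{HL} were the first to treat $g=g(x,y)$ with feedback. Their fast motion is a uniformly elliptic diffusion on a compact manifold. Li and Sieber treated fast fractional dynamics that contract at large distances \cite{LS1}, and evolution equations without feedback \cite{LS2}. Rates and fluctuations are studied in \cite{BGS,LPSY,YX,Num}. To our knowledge, every theorem that allows both $g=g(x,y)$ and feedback assumes a quantitative rate of mixing.

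There is a reason for this assumption. Young's inequality bounds $\int g(X^\eps,Y^\eps)\d B$ by a H\"older norm of $Y^\eps$, which diverges as $\eps\to0$. There is no It\^o isometry to replace it. The recent past of an fBm predicts its next increment, so a bounded adapted integrand that varies on the time scale $\eps$ can have an integral of order $\eps^{H-1}$. Through the feedback, $Y^\eps$ does receive information about that past, and the existing proofs use the speed at which it forgets. A volume-preserving flow need not forget anything. For such fast motions even the tightness of $X^\eps$ appears to have been unknown.

This paper firstly proves a decoupling inequality (see Theorem \ref{thm-dec}). Suppose that the measures $\mu^x$ have densities that are regular in $x$, and start $Z^\eps=(X^\eps,Y^\eps)$ from a suitable reference measure. Then, for every bounded Lipschitz function $U$,
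\[
\E\exp\Big(\int_0^1U(Z^\eps_t)\cdot\d B_t-C_H\|U(Z^\eps)\|_\H^2\Big)\le C_0,
\]
where $\|a\|_\H^2$ is the variance of $\int a\cdot\d B$ for deterministic $a$. The constants do not depend on $\eps$ or on the fast dynamics, and no ergodicity is assumed.

Secondly, we deduce that averaging holds as soon as $\mu^x$ is ergodic for almost every $x$ (see Theorem \ref{thm-ave}). For quasi-periodic fast motions we show that the mean error is of order $\eps^{H-1/2}$ in spite of the resonances, and that this order is optimal (see Theorem \ref{thm-rate}). Formally, $H=1$ gives Neishtadt's estimate. Finally, we give a smooth example in which the fast motion has a globally attracting equilibrium and yet $X^\eps$ diverges (see Proposition \ref{prop-ex}).

Two restrictions should be pointed out. The slow variable is finite-dimensional, unlike in \cite{PIX}. As in Anosov's theorem, the initial law is absolutely continuous, whereas \cite{HL} allows any initial point.

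The proof of the decoupling inequality borrows the idea of the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}. That decomposition concerns symmetric Markov processes. Here we split the covariance matrix of the fractional noise into its two triangular parts. Each part is controlled by the whole, in the manner of a sector condition \cite{KLO}, and each gives an exact Girsanov identity, one forward and one backward in time. The Jacobian of the time reversal is an integral of the same kind and can be absorbed, much as in Cruzeiro's estimates for quasi-invariant flows \cite{Cr}. We also use the freezing argument of \cite{An,Kh}, the separation of resonant zones of \cite{Ne}, and a stability lemma from \cite{HL}.

Section \ref{se-2} fixes the notation. Section \ref{se-3} constructs the solution and proves the decoupling inequality. Section \ref{se-4} contains the two averaging theorems. The example is given in Appendix A, and two technical lemmas are proved in Appendix B.

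\section{Preliminaries}\label{se-2}
We work on the time interval $[0,1]$. Any other bounded interval reduces to it by scaling. We write $[f]_{\gamma;J}$ for the $\gamma$-H\"older seminorm on an interval $J$ and put $\|f\|_{\gamma;J}=\sup_J|f|+[f]_{\gamma;J}$, omitting $J$ when $J=[0,1]$. For $\beta+\gamma>1$ the Young integral satisfies
\begin{equation}\label{young}
\Big|\int_s^tf\,\d w-f_s(w_t-w_s)\Big|\le C[f]_{\beta;[s,t]}[w]_{\gamma;[s,t]}|t-s|^{\beta+\gamma}.
\end{equation}
The next lemma is classical. The quantitative bounds are \cite[Lemma 2.2]{HL} and its proof, which does not use the dimension of the state space.

\begin{lem}\label{lem-young}
Let $\gamma>\frac12$, $1-\gamma<\beta\le\gamma$ and $w\in C^\gamma([0,1];\R^k)$. Let $\mathcal V$ be a Hilbert space and $\sigma\in C_b^2(\mathcal V;L(\R^k,\mathcal V))$. For $\zeta\in C^\beta$, the equation $z=\zeta+\int_0^\cdot\sigma(z)\d w$ has a unique solution in $C^\beta$. There are $c,C>0$, depending only on $\sigma,\beta,\gamma$, such that
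\[
[z]_{\beta;J}\le C\big([\zeta]_{\beta;J}+[w]_\gamma\big)\qquad\text{whenever }|J|^\gamma[w]_\gamma\le c .
\]
If $\tilde z$ is the solution for $\tilde\zeta$, and $\tilde\zeta_0=\zeta_0$, then
\[
\|z-\tilde z\|_\beta\le C\exp\big(C[w]_\gamma^{1/\gamma}+C[\zeta]_\beta^{1/\beta}+C[\tilde\zeta]_\beta^{1/\beta}\big)\|\zeta-\tilde\zeta\|_\beta .
\]
\end{lem}

Put $\vartheta=H-\frac12$ and $c_H=H(2H-1)$. For $a\in L^2([0,1];\R^m)$, extended by zero and with Fourier transform $\hat a$, the variance of $\int a\cdot\d B$ is
\begin{equation}\label{Hnorm}
\|a\|_\H^2=c_H\iint a(s)\cdot a(t)|t-s|^{2H-2}\d s\,\d t=c_H'\int_\R|\hat a(v)|^2|v|^{-2\vartheta}\d v .
\end{equation}
If $a$ is supported in an interval $J$, then
\begin{equation}\label{HLS}
\|a\|_\H\le|J|^H\|a\|_\infty,\qquad\|a\|_\H\le C\|a\|_{L^{1/H}} .
\end{equation}
The second bound is the Hardy--Littlewood--Sobolev inequality; see \cite{MMV}.

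Let $\mathcal D_n(J)$ be the partition of $J$ into $2^n$ equal intervals, and let $\mathcal D_n=\mathcal D_n([0,1])$. The following lemma is proved in Appendix B.

\begin{lem}\label{lem-haar}
For every interval $J\subset[0,1]$ and $a\in L^2(J)$,
\[
\|\1_Ja\|_\H\le C\sum_{n\ge0}(2^{-n}|J|)^{H-1}\Big(\sum_{K\in\mathcal D_n(J)}\Big|\int_Ka\,\d t\Big|^2\Big)^{1/2}.
\]
\end{lem}

We write $\|\cdot\|_{L^p}$ for the norm of a random variable in $L^p(\P)$. Constants $c,C$ may change from line to line. They do not depend on $\eps$ unless we say so.

\section{Mixed equations driven by fBm and Bm}\label{se-3}
Let $V,V'$ be separable Hilbert spaces, with $W$ cylindrical on $V'$. The fast state space $\mathcal Y$ is either $V$ or $\T^n=(\R/2\pi\mathbb Z)^n$. In the second case $A=0$, and the equations are read on the cover $V=\R^n$. Put $E=\R^d\times\mathcal Y$. The frozen equation is
\begin{equation}\label{frozen}
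\d Y^{x,y}_t=\big(AY^{x,y}_t+F(x,Y^{x,y}_t)\big)\d t+G(x,Y^{x,y}_t)\,\d W_t,\qquad Y^{x,y}_0=y .
\end{equation}
We make the following assumptions.
\begin{enumerate}
\item[(A1)] $A$ is self-adjoint and non-positive. The maps $F:E\to V$ and $G:E\to L_2(V',V)$ are Lipschitz, where $L_2$ denotes the Hilbert--Schmidt operators.
\item[(A2)] $b:E\to\R^d$ and $g:E\to\R^{d\times m}$ are of class $C_b^2$.
\item[(A3)] There are a probability measure $\mu$ on $\mathcal Y$ and a measurable function $\rho>0$ on $E$ such that, for every $x$, $\mu^x=\rho(x,\cdot)\mu$ is an invariant probability measure of \eqref{frozen}. The function $\rho$ is $C^2$ in $x$, and $\nabla_x\log\rho$ and $\nabla_x^2\log\rho$ are bounded.
\end{enumerate}
Let $\pi$ be the probability density on $\R^d$ proportional to $\exp(-\sqrt{1+|x|^2})$. Our reference measure is
\[
\nu(\d x,\d y)=\varrho(x,y)\,\d x\,\mu(\d y),\qquad\varrho(x,y)=\pi(x)\rho(x,y).
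\]
The first two $x$-derivatives of $\log\varrho$ are bounded.

The initial value $Z_0=(X_0,Y_0)$ is always independent of $(B,W)$. Fix $\gamma\in(\frac12,H)$ and $\beta\in(1-\gamma,\frac12)$. A solution of \eqref{sys} is a process $Z^\eps=(X^\eps,Y^\eps)$ with paths in $C^\beta$, adapted to $\mathscr G_t=\sigma(Z_0,B,W|_{[0,t]})$, that solves the first equation in Young's sense and the second in the mild sense.

We shall approximate it by a splitting scheme $Z^h=(X^h,Y^h)$, started at $Z_0$, on the grid $t_i=ih$. For $t\in[t_i,t_{i+1}]$, put
\[
X^h_t=X^h_{t_i}+b(Z^h_{t_i})(t-t_i)+g(Z^h_{t_i})(B_t-B_{t_i}),
\]
and let $Y^h$ solve the second equation of \eqref{sys} with the slow variable frozen at $X^h_{t_{i+1}}$. The next lemma is a variant of the well-posedness results in \cite{GN,PIX}. It is proved in Appendix B.

\begin{lem}\label{lem-wp}
Assume {\rm(A1)--(A3)}, and let the law of $Z_0$ be absolutely continuous with respect to $\nu$. For each $\eps$, the system \eqref{sys} has a unique solution, and $\|Z^h-Z^\eps\|_\beta\to0$ in probability as $h\to0$.
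\end{lem}

\begin{thm}\label{thm-dec}
Assume {\rm(A1)--(A3)}, and let $Z_0$ have law $\nu$. For all $\eps$, all $0\le s<t\le1$ and all bounded Lipschitz $U:E\to\R^m$,
\begin{equation}\label{dec}
\E\exp\Big(\int_s^tU(Z^\eps_r)\cdot\d B_r-C_H\big\|\1_{[s,t]}U(Z^\eps)\big\|_\H^2\Big)\le C_0 .
\end{equation}
Moreover, for every $q>1$ and every Borel function $\varphi$,
\begin{equation}\label{dens}
\E|\varphi(Z^\eps_t)|\le C_q\|\varphi\|_{L^q(\nu)} .
\end{equation}
The constant $C_H$ depends only on $H$. The constants $C_0$ and $C_q$ depend only on $H,d,m$, the bounds in {\rm(A2)} and {\rm(A3)}, and, for $C_q$, on $q$.
\end{thm}

If $Z^\eps$ were independent of $B$, then \eqref{dec} would be an equality with $C_H=\frac12$ and $C_0=1$. The proof has four steps. Throughout, $h=t/N$ and $\xi_i=B_{t_{i+1}}-B_{t_i}$ for $0\le i<N$.

\para{Step 1: A forward-backward decomposition.}
Identify $u=(u_i)\in(\R^m)^N$ with the step function equal to $u_i$ on $[t_i,t_{i+1})$. Write $\langle u,u'\rangle=\sum_iu_i\cdot u_i'$ and $|u|^2=\langle u,u\rangle$. The matrix $\Sigma_{ij}=\E[\xi_i^1\xi_j^1]$ acts on each of the $m$ coordinates, and $\langle u,\Sigma u\rangle=\|u\|_\H^2$.

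We have $\hat u(v)=\widehat{\1_{[0,h]}}(v)\sum_ju_je^{-\i jhv}$. For $|v|\le\pi/h$ the first factor has modulus at least $2h/\pi$. Restricting \eqref{Hnorm} to these $v$ and using Parseval's identity, we get
\begin{equation}\label{lower}
h^{2H}|u|^2\le C\|u\|_\H^2 .
\end{equation}
In particular $\Sigma$ is invertible. Write $\Sigma=\Sigma^++\Sigma^-$, where
\[
(\Sigma^+u)_j=\sum_{i\le j}\Sigma_{ji}u_i,\qquad(\Sigma^-u)_j=\sum_{i>j}\Sigma_{ji}u_i ,
\]
and define $M^\pm(u)=\langle\Sigma^\pm u,\Sigma^{-1}\xi\rangle$. Then
\begin{equation}\label{fb}
\langle u,\xi\rangle=M^+(u)+M^-(u).
\end{equation}

\begin{lem}\label{lem-gir}
There is $K$, depending only on $H$, with the following properties. Let $u$ be a measurable function of $\xi$ and of random variables independent of $\xi$.
\begin{enumerate}
\item[(i)] If each $u_i$ depends on $\xi$ only through $(\xi_l)_{l<i}$, then $\E\exp(M^+(u)-K\|u\|_\H^2)\le1$.
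\item[(ii)] If each $u_i$ depends on $\xi$ only through $(\xi_l)_{l\ge i}$, then $\E\exp(M^-(u)-K\|u\|_\H^2)\le1$.
\end{enumerate}
\end{lem}
\para{Proof:} Let
\[
\mathcal K(u,u')=c_H\iint_{r<r'}u(r)\cdot u'(r')\,(r'-r)^{2H-2}\,\d r\,\d r' .
\]
The Fourier transform of $r_+^{2H-2}$ is $\Gamma(2\vartheta)(\i v)^{-2\vartheta}$, which has modulus $\Gamma(2\vartheta)|v|^{-2\vartheta}$. By \eqref{Hnorm} and the Cauchy--Schwarz inequality, $|\mathcal K(u,u')|\le C\|u\|_\H\|u'\|_\H$. The diagonal cells contribute half of $\Sigma_{ii}=h^{2H}$ to $\mathcal K$, so
\[
\langle\Sigma^+u,u'\rangle=\mathcal K(u,u')+\tfrac12h^{2H}\langle u,u'\rangle,\qquad
\langle\Sigma^-u,u'\rangle=\mathcal K(u',u)-\tfrac12h^{2H}\langle u,u'\rangle .
\]
With \eqref{lower} this gives $|\langle\Sigma^\pm u,u'\rangle|\le C\|u\|_\H\|u'\|_\H$. Put $w=\Sigma^\pm u$. By duality,
\begin{equation}\label{sector}
\tfrac12\langle w,\Sigma^{-1}w\rangle=\tfrac12\sup_{u'\ne0}\frac{\langle w,u'\rangle^2}{\langle u',\Sigma u'\rangle}\le K\|u\|_\H^2 .
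\end{equation}

Condition on the auxiliary variables. In case (i), $w_j$ depends only on $(\xi_l)_{l<j}$. In case (ii), it depends only on $(\xi_l)_{l>j}$. In both cases the map $\xi\mapsto\xi-w(\xi)$ is triangular, and it preserves Lebesgue measure by Fubini's theorem. If $p$ is the Gaussian density of $\xi$, then
\[
\E\exp\big(\langle w,\Sigma^{-1}\xi\rangle-\tfrac12\langle w,\Sigma^{-1}w\rangle\big)=\int p(\xi-w(\xi))\,\d\xi=1 .
\]
Now use \eqref{sector}. \qed

\para{Step 2: Time reversal of the scheme.}
Choose $c_0\in(0,1)$ such that $|\nabla_x(bh+g\eta)|\le\frac12$ whenever $h\le c_0$ and $|\eta|\le c_0$, and assume $h\le c_0$. For $|\eta|\le c_0$, put
\[
\psi_\eta(x,y)=\big(x+b(x,y)h+g(x,y)\eta,\;y\big),\qquad
j_\eta(z)=\frac{\varrho(\psi_\eta z)}{\varrho(z)}\det\big(I+\nabla_x(bh+g\eta)(z)\big).
\]
For $|\eta|>c_0$, put $\psi_\eta=\mathrm{id}$ and $j_\eta=1$. For each $y$, the map $\psi_\eta$ is a diffeomorphism in $x$. Hence
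\begin{equation}\label{cov}
\int\varphi(\psi_\eta z)\,j_\eta(z)\,\nu(\d z)=\int\varphi\,\d\nu .
\end{equation}
Let $g_l$ be the columns of $g$, and define the bounded function $D:E\to\R^m$ by $D_l=\varrho^{-1}\mathrm{div}_x(\varrho g_l)$. By Taylor's formula,
\begin{equation}\label{logj}
|\log j_\eta(z)-D(z)\cdot\eta|\le C(h+|\eta|^2),\qquad|\eta|\le c_0 .
\end{equation}

Let $\mathsf P((x,y),\cdot)$ be the law of $(x,Y^{x,y}_{h/\eps})$. By (A3), this kernel preserves $\nu$. Given $\xi$, let $(Z_i)_{0\le i\le N}$ be the Markov chain with initial law $\nu$ and transitions $Z_{i+1}\sim\mathsf P(\psi_{\xi_i}Z_i,\cdot)$. We construct it from the same $Z_0$ and $W$ as the scheme. Then $Z_i=Z^h_{t_i}$ for all $i$ on the event
\[
\Omega_h=\Big\{\sum_i|\xi_i|^2\le c_0^2\Big\}.
\]
Since $\E\sum_i|\xi_i|^2\le mh^{2H-1}$, we have $\P(\Omega_h)\to1$.

As $E$ is Polish and $\nu\mathsf P=\nu$, there is a Markov kernel $\mathsf P^*$ with $\nu(\d z)\mathsf P(z,\d z')=\nu(\d z')\mathsf P^*(z',\d z)$. Let $\mathsf P^*_\eta(z',\cdot)$ be the image of $\mathsf P^*(z',\cdot)$ under $\psi_\eta^{-1}$. By \eqref{cov},
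\[
j_\eta(z)\,\nu(\d z)\,\mathsf P(\psi_\eta z,\d z')=\nu(\d z')\,\mathsf P_\eta^*(z',\d z).
\]
Applying this $N$ times gives, for each fixed $\xi$,
\begin{equation}\label{rev}
\nu(\d z_0)\prod_{i<N}j_{\xi_i}(z_i)\,\mathsf P(\psi_{\xi_i}z_i,\d z_{i+1})=\nu(\d z_N)\prod_{i<N}\mathsf P^*_{\xi_i}(z_{i+1},\d z_i).
\end{equation}
Put $\mathcal J=\prod_{i<N}j_{\xi_i}(Z_i)$. By \eqref{rev}, $\mathcal J\cdot\P$ is a probability measure. Under it, $\xi$ keeps its Gaussian law, $Z_N$ has law $\nu$ and is independent of $\xi$, and $Z_i$ is drawn from $\mathsf P^*_{\xi_i}(Z_{i+1},\cdot)$.

Any Markov kernel on a Polish space can be realized as a measurable function of the current state and an independent uniform variable. So, in law and up to variables independent of $\xi$, the point $Z_i$ is a function of $(\xi_l)_{l<i}$ under $\P$, and a function of $(\xi_l)_{l\ge i}$ under $\mathcal J\cdot\P$. Lemma \ref{lem-gir} therefore shows that, whenever $u_i=f_i(Z_i)$ with $f_i$ bounded and measurable,
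\begin{equation}\label{two}
\E\exp\big(M^+(u)-K\|u\|_\H^2\big)\le1,\qquad\E\big[\mathcal J\exp\big(M^-(u)-K\|u\|_\H^2\big)\big]\le1 .
\end{equation}

\para{Step 3: Absorbing the Jacobian.}
Let $\delta_i=D(Z_i)$. By \eqref{logj}, $|\log\mathcal J-\langle\delta,\xi\rangle|\le C$ on $\Omega_h$. Take $u$ as in \eqref{two} and put $u'=2u-\delta$, which is of the same form. By \eqref{fb}, on $\Omega_h$,
\[
2\langle u,\xi\rangle=\langle u',\xi\rangle+\langle\delta,\xi\rangle\le M^+(u')+M^-(u')+\log\mathcal J+C .
\]
The Cauchy--Schwarz inequality and \eqref{two}, applied to $u'$, give
\[
\E\big[\1_{\Omega_h}\exp\big(\langle u,\xi\rangle-K\|u'\|_\H^2\big)\big]\le e^{C/2}.
\]
By \eqref{HLS}, $\|u'\|_\H^2\le8\|u\|_\H^2+2\|D\|_\infty^2$. With $C_H=8K$, we obtain
\begin{equation}\label{disc}
\E\big[\1_{\Omega_h}\exp\big(\langle u,\xi\rangle-C_H\|u\|_\H^2\big)\big]\le C_0 .
\end{equation}
The choice $u=-\delta/(q-1)$ shows that $\E[\1_{\Omega_h}\mathcal J^{-1/(q-1)}]\le C_q$. H\"older's inequality then gives
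\begin{equation}\label{discdens}
\E\big[\1_{\Omega_h}|\varphi(Z_N)|\big]\le\E\big[\mathcal J|\varphi(Z_N)|^q\big]^{\frac1q}\,\E\big[\1_{\Omega_h}\mathcal J^{-\frac1{q-1}}\big]^{1-\frac1q}\le C_q\|\varphi\|_{L^q(\nu)} .
\end{equation}
The kernel $\mathsf P$ has entered only through the invariance of $\nu$, so the constants do not depend on $\eps$, $A$, $F$ or $G$.

\para{Step 4: Letting $h\to0$.}
Take $u_i=\1_{\{t_i\ge s\}}U(Z_i)$ and keep $\eps$ fixed. By Lemma \ref{lem-wp}, $U(Z^h)\to U(Z^\eps)$ uniformly in probability, and the $C^\beta$ norms are tight. So the convergence holds in $C^{\beta'}$ for $1-\gamma<\beta'<\beta$. By \eqref{young} and \eqref{HLS},
\[
\langle u,\xi\rangle\to\int_s^tU(Z^\eps)\cdot\d B,\qquad\|u\|_\H\to\|\1_{[s,t]}U(Z^\eps)\|_\H
\]
in probability. Fatou's lemma turns \eqref{disc} into \eqref{dec}. Likewise \eqref{discdens} gives \eqref{dens} for bounded continuous $\varphi$. It extends to Borel functions, since bounded continuous functions are dense in $L^q$ of any finite measure on $E$. \qed

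\section{Fast-slow systems driven by fBm and Bm}\label{se-4}
Under (A2) and (A3), differentiation under the integral sign shows that $\bar b$ and $\bar g$ are of class $C_b^2$. By Lemma \ref{lem-young}, the averaged equation \eqref{ave} has a unique solution. The only ergodic assumption that we need is the following.
\begin{enumerate}
\item[(A4)] For Lebesgue almost every $x$, the measure $\mu^x$ is ergodic for \eqref{frozen}.
\end{enumerate}

\begin{thm}\label{thm-ave}
Assume {\rm(A1)--(A4)}, and let the law of $Z_0$ be absolutely continuous with respect to $\d x\,\mu(\d y)$. Then, for every $\gamma<H$,
\[
\lim_{\eps\to0}\|X^\eps-\bar X\|_\gamma=0\qquad\text{in probability.}
\]
If the law of $Z_0$ has a bounded density with respect to $\nu$, the convergence holds in $L^p$ for every $p<\infty$.
\end{thm}

\begin{rem}{\rm
The measure $\mu$ may be carried by an invariant compact submanifold of $V=\R^n$. So the theorem applies to flows and diffusions on compact manifolds that have positive invariant densities as in (A3) and are ergodic for almost every $x$. This includes linear flows on tori, geodesic flows in negative curvature and degenerate diffusions.

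It also applies to infinite-dimensional gradient systems. Let $A$ have a bounded inverse, let $Q>0$ be of trace class and commute with $A$, and take $G=\sqrt{2Q}$ and $F=-Q\nabla_y\mathcal U$. Suppose that $\mathcal U$ is bounded, has two bounded $x$-derivatives and has a Lipschitz gradient. Then $\mu$ is Gaussian and $\rho(x,\cdot)$ is proportional to $e^{-\mathcal U(x,\cdot)}$. The potential may have many wells, which the dissipativity conditions of \cite{PIX} exclude.}
\end{rem}

For the rate of convergence we turn to the classical setting of multi-frequency averaging.
\begin{enumerate}
\item[(B1)] $\mathcal Y=\T^n$, $G=0$ and $F(x,y)=\omega(x)$. The functions $b$, $g$ and $\nabla\omega$ are smooth and bounded with all their derivatives. There is a closed set $\mathcal O\subset\R^d$, possibly $\R^d$ itself, such that $b(x,\cdot)$ and $g(x,\cdot)$ vanish for $x\notin\mathcal O$, and for some $C,\tau\ge0$,
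\[
\int_{\mathcal O}\1_{\{|k\cdot\omega(x)|\le u\}}\,\pi(x)\,\d x\le C|k|^\tau u\qquad\text{for all }k\in\mathbb Z^n\setminus\{0\},\ u>0 .
\]
\end{enumerate}
Then (A1)--(A3) hold with $\rho=1$ and $\mu$ the Haar measure. The last condition holds if $\mathcal O$ is compact and $\nabla\omega$ has rank $n$ on $\mathcal O$, which is Kolmogorov's non-degeneracy condition. It also holds if $\omega$ is a constant Diophantine vector. A perturbation of the angles by further terms in $\d t$ and $\d B$ is covered too: write the angles as $Y^\eps+\Theta^\eps$, and count $\Theta^\eps$ among the slow variables.

\begin{thm}\label{thm-rate}
Assume {\rm(B1)}, and let the law of $Z_0$ have a bounded density with respect to $\nu$. Then, for $1\le p<1/H$,
\[
\Big\|\sup_{t\in[0,1]}|X^\eps_t-\bar X_t|\Big\|_{L^p}\le C\eps^{H-\frac12}.
\]
\end{thm}

\begin{rem}{\rm
The exponent is optimal. Take $d=2$, $n=m=1$, $\omega(x)=x^1$, $b=0$, $g=(0,\cos y)$ and $Z_0\sim\nu$. The error at time $1$ is $\int_0^1a\,\d B$, where $a(t)=\cos(Y_0+X_0^1t/\eps)$. Given $Z_0$, it is Gaussian with variance $\|a\|_\H^2$. If $1\le X_0^1\le2$, then $\int_0^1a^2\,\d t\to\frac12$, and $|\hat a(v)|\le C/|v|$ for $|v|\ge4/\eps$. So almost all the $L^2$ mass of $\hat a$ lies in $|v|\le4/\eps$, and \eqref{Hnorm} gives $\|a\|_\H\ge c\eps^{H-1/2}$.}
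\end{rem}

One might hope to replace (A3) and the condition on the initial law by unique ergodicity. The following result, proved in Appendix A, shows that this is impossible.

\begin{prop}\label{prop-ex}
For every $H\in(\frac12,1)$ there is a system \eqref{sys} with $\mathcal Y=\R^3$, $A=0$, $G=0$ and $b,g,F\in C_b^\infty$ that has the following properties. Every trajectory of \eqref{frozen} converges to an equilibrium $y^*(x)$ that is linear in $x$, and the averaged coefficients are constant. Nevertheless, from a suitable initial point, $|X^\eps_1|\to\infty$ in probability as $\eps\to0$.
\end{prop}

\subsection{A priori estimates}
The law of $(Z_0,B,W)$ has a density, independent of $\eps$, with respect to the law obtained when $Z_0\sim\nu$. It is therefore enough to prove both theorems for $Z_0\sim\nu$, and we assume this from now on. For an interval $J$ and a bounded Lipschitz function $U$, put
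\[
I_J(U)=\int_JU(Z^\eps)\cdot\d B,\qquad Q_J(U)=\|\1_JU(Z^\eps)\|_\H .
\]

\begin{lem}\label{lem-apriori}
Assume {\rm(A1)--(A3)}.
\begin{enumerate}
\item[(i)] For $\gamma<H$ and $\|U\|_\infty\le1$, we have $\E\exp\big(c\,[\int_0^\cdot U(Z^\eps)\cdot\d B]_\gamma^2\big)\le C$.
\item[(ii)] For $1\le p<p'$ and any intervals $J_1,\dots,J_M$,
\[
\big\|\max_l|I_{J_l}(U)|\big\|_{L^p}\le C\sqrt{\log(2M)}\,\big\|\max_lQ_{J_l}(U)\big\|_{L^{p'}} .
\]
\item[(iii)] For $1/H\le p<q$, we have $\|I_J(U)\|_{L^p}\le C|J|^H\|U\|_{L^q(\nu)}$.
\end{enumerate}
The constants do not depend on $U$ or on the intervals.
\end{lem}
\para{Proof:} Apply \eqref{dec} to $\pm\lambda U$, use Markov's inequality and optimize over $\lambda$. This gives
\begin{equation}\label{tail}
\P\big(|I_J(U)|>r,\ Q_J(U)\le v\big)\le2C_0\exp\Big(-\frac{r^2}{4C_Hv^2}\Big),\qquad r,v>0 .
\end{equation}
Since $Q_J(U)\le|J|^H\|U\|_\infty$, part (i) follows from the Garsia--Rodemich--Rumsey inequality \cite[Appendix A]{FV}.

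For (ii), rescale $U$ so that $\|\max_lQ_{J_l}\|_{L^{p'}}=1$. (If this norm vanishes, so do the integrals, by \eqref{tail}.) Fix $\theta\in(p/p',1)$. By \eqref{tail} with $v=r^\theta$,
\[
\P\Big(\max_l|I_{J_l}|>r\sqrt{\log(2M)}\Big)\le r^{-\theta p'}+2C_0M\exp\big(-cr^{2-2\theta}\log(2M)\big).
\]
For large $r$, the last term is at most $C\exp(-c'r^{2-2\theta})$, uniformly in $M$. Integrating against $r^{p-1}\d r$ proves (ii).

For (iii), take $p<p'<q$. By \eqref{HLS} and H\"older's inequality,
\[
Q_J(U)^{p'}\le C|J|^{Hp'-1}\int_J|U(Z^\eps_t)|^{p'}\d t .
\]
Take expectations, and use \eqref{dens} and (ii). \qed

\vskip .4\baselineskip
Define the residual
\[
R^\eps_t=\int_0^t(b-\bar b)(Z^\eps_s)\,\d s+\int_0^t(g-\bar g)(Z^\eps_s)\,\d B_s ,
\]
so that
\begin{equation}\label{resid}
X^\eps_t=X_0+R^\eps_t+\int_0^t\bar b(X^\eps_s)\,\d s+\int_0^t\bar g(X^\eps_s)\,\d B_s .
\end{equation}
By Lemma \ref{lem-apriori}, for every $\gamma<H$,
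\begin{equation}\label{unif}
\sup_\eps\E\exp\big(c[X^\eps]_\gamma^2+c[R^\eps]_\gamma^2\big)<\infty,\qquad\|X^\eps_t-X^\eps_s\|_{L^2}\le C|t-s|^H .
\end{equation}
In the rest of this section, $U$ denotes a component of $b-\bar b$ or a row of $g-\bar g$. Thus $U$ is bounded and Lipschitz, and $\bar U=0$.

\subsection{The proof of Theorem \ref{thm-ave}}
We may assume that $\gamma\in(\frac12,H)$.

\para{Step 1: Time averages.}
For $L>0$, put
\[
u_L(x,y)=\E\Big|\frac1L\int_0^LU(x,Y^{x,y}_r)\,\d r\Big| .
\]
By (A4) and the mean ergodic theorem, $\int u_L(x,y)^2\mu^x(\d y)\to0$ as $L\to\infty$ for almost every $x$. By dominated convergence, $\|u_L\|_{L^2(\nu)}\to0$.

On $[s,s+L\eps]$, let $\tilde Y$ solve the fast equation from $Y^\eps_s$, with the slow variable frozen at $X^\eps_s$. By (A1) and the It\^o isometry,
\[
\E|Y^\eps_r-\tilde Y_r|^2\le\frac{C(1+L)}\eps\int_s^r\E\big[|X^\eps_v-X^\eps_s|^2+|Y^\eps_v-\tilde Y_v|^2\big]\d v .
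\]
Gronwall's lemma, after the usual localization, and \eqref{unif} give $\|Y^\eps_r-\tilde Y_r\|_{L^2}\le C_L\eps^H$. Given $\mathscr G_s$, the process $\tilde Y_{s+\eps\cdot}$ solves \eqref{frozen}. Hence, by \eqref{dens},
\[
\E\Big|\int_s^{s+L\eps}U(Z^\eps_r)\,\d r\Big|\le L\eps\big(\E u_L(Z^\eps_s)+C_L\eps^H\big)\le L\eps\big(C\|u_L\|_{L^2(\nu)}+C_L\eps^H\big).
\]
Cut a fixed interval $K$ into such blocks and a remainder of length at most $L\eps$. Letting $\eps\to0$ and then $L\to\infty$, we obtain
\begin{equation}\label{timeav}
\lim_{\eps\to0}\E\Big|\int_KU(Z^\eps_r)\,\d r\Big|=0 .
\end{equation}

\para{Step 2: The residual vanishes.}
Apply Lemma \ref{lem-haar} to $a=U(Z^\eps)$. The $n$th term of the series is at most $C2^{-n\vartheta}$, and it tends to zero in $L^1$ by \eqref{timeav}. So $Q_J(U)\to0$ in probability for every $J$. By \eqref{tail}, $I_J(U)\to0$ in probability.

Together with \eqref{timeav}, this shows that $R^\eps_t\to0$ in probability for each $t$. The bound \eqref{unif}, with an exponent in $(\gamma,H)$, and interpolation then give $\|R^\eps\|_\gamma\to0$ in every $L^p$.

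\para{Step 3: Conclusion.}
Apply Lemma \ref{lem-young} to \eqref{resid} and \eqref{ave}, with $w_t=(t,B_t)$ and $\beta=\gamma$:
\[
\|X^\eps-\bar X\|_\gamma\le C\exp\big(C[B]_\gamma^{1/\gamma}+C[R^\eps]_\gamma^{1/\gamma}\big)\|R^\eps\|_\gamma .
\]
Since $1/\gamma<2$, the exponential has bounded moments of all orders, by Fernique's theorem and \eqref{unif}. The theorem follows. \qed

\subsection{The proof of Theorem \ref{thm-rate}}
\para{Step 1: Time averages across resonances.}
For $0<r\le1$, put
\[
\lambda_r=\min\big\{1,\ \max\{\eps/r,\ (\eps r^{H-1})^{1/2}\}\big\}.
\]
We claim that, for $q\ge1/H$, $0<\sigma<1/q$ and every interval $K$ of length $r$,
\begin{equation}\label{block}
\Big\|\int_KU(Z^\eps_t)\,\d t\Big\|_{L^q}\le Cr\lambda_r^\sigma .
\end{equation}
We may assume that $U$ is scalar and that $\lambda=\lambda_r<1$. Expand $U=\sum_{k\ne0}U_k(x)e^{\i k\cdot y}$. The coefficients are supported in $\mathcal O$, and they decay faster than any power of $|k|$, together with their derivatives. The function
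\[
\chi(x,y)=\sum_{k\ne0}\frac{U_k(x)e^{\i k\cdot y}}{\lambda-\i k\cdot\omega(x)}
\]
belongs to $C_b^\infty$ and solves $\lambda\chi-\omega\cdot\nabla_y\chi=U$. Put $s=1/\sigma>q$. By (B1), for $j=1,2$,
\[
\int_{\mathcal O}|\lambda-\i k\cdot\omega(x)|^{-js}\pi(x)\,\d x\le C|k|^\tau\lambda^{1-js}.
\]
Therefore $\|\chi\|_{L^s(\nu)}\le C\lambda^{\sigma-1}$ and $\|\nabla_x\chi\|_{L^s(\nu)}\le C\lambda^{\sigma-2}$. For $K=[t_1,t_2]$, the chain rule for Young integrals gives
\[
\int_KU(Z^\eps)\,\d t=\lambda\int_K\chi(Z^\eps)\,\d t-\eps\big(\chi(Z^\eps_{t_2})-\chi(Z^\eps_{t_1})\big)+\eps\int_K\nabla_x\chi(Z^\eps)\cdot\big(b\,\d t+g\,\d B\big).
\]
By \eqref{dens} and Lemma \ref{lem-apriori}(iii), the $L^q$ norm of the right-hand side is at most
\[
C\lambda^\sigma\big(r+\eps\lambda^{-1}+\eps\lambda^{-2}r^H\big).
\]
By the choice of $\lambda$, each term in the bracket is at most $r$. This proves \eqref{block}.

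\para{Step 2: The norms $Q_J$.}
Let $J$ be a dyadic subinterval of $[0,1]$. Let $S_J$ be the series in Lemma \ref{lem-haar} for $a=U(Z^\eps)$, indexed by the dyadic lengths $r\le|J|$. Then
\begin{equation}\label{SJ}
Q_J(U)+\Big|\int_JU(Z^\eps)\,\d t\Big|\le CS_J .
\end{equation}
Put $r_*=\eps^{1/(1+H)}$, and write $S_J=S_J'+S_J''$, where $S_J'$ contains the terms with $r\le r_*$.

For $r\le r_*$ we have $\lambda_r=\min\{1,\eps/r\}$. Since $\vartheta<\frac12$, we can choose $q>2$ and $\sigma$ with $\vartheta<\sigma<1/q$. By Minkowski's inequality and \eqref{block},
\begin{equation}\label{S1}
\|S_J'\|_{L^q}\le C\sum_rr^{H-1}\Big(\frac{|J|}r\Big)^{1/2}r\lambda_r^\sigma\le C|J|^{1/2}\sum_rr^\vartheta\min\{1,\eps/r\}^\sigma\le C\eps^\vartheta|J|^{1/2}.
\end{equation}

For $r>r_*$ we have $\lambda_r=(\eps r^{H-1})^{1/2}$. This decreases geometrically in dyadic $r$, and it is at most $\eps^{H/(1+H)}$. Bound the $\ell^2$ norm in $S''_J$ by the $\ell^{1/H}$ norm, and use \eqref{block} with exponent $1/H$ and any $\sigma'<H$:
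\begin{equation}\label{S2}
\|S_J''\|_{L^{1/H}}\le C\sum_{r>r_*}r^{H-1}\Big(\frac{|J|}r\Big)^Hr\lambda_r^{\sigma'}\le C|J|^H\eps^{\sigma'H/(1+H)}=C|J|^H\eps^{\vartheta+\kappa}.
\end{equation}
Because $H<1$, we have $H^2/(1+H)>\vartheta$. So $\kappa>0$ when $\sigma'$ is close to $H$.

Note that $S_J''=0$ if $|J|\le r_*$. Bounding a maximum by an $\ell^q$ or $\ell^{1/H}$ norm, we deduce from \eqref{S1} and \eqref{S2} that
\begin{equation}\label{Smax}
\|S_J\|_{L^{1/H}}\le C\eps^\vartheta|J|^{1/2},\qquad
\Big\|\max_{J\in\mathcal D_l}S_J\Big\|_{L^{1/H}}\le C\eps^\vartheta2^{-l(\frac12-\frac1q)}+C\eps^{\vartheta+\kappa}\1_{\{2^{-l}>r_*\}} .
\end{equation}

\para{Step 3: The residual.}
Fix $\gamma\in(\frac12,H)$. Write $R^\eps_J$ for the increment of $R^\eps$ over $J$, and put
\[
\mathcal N=\sum_{l\ge0}\Big(\max_{J\in\mathcal D_l}|R^\eps_J|+2^{-l\gamma}\sum_{J\in\mathcal D_l}|R^\eps_J|\Big).
\]
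Let $1\le p'<1/H$. By \eqref{SJ}, \eqref{Smax} and Lemma \ref{lem-apriori}(ii),
\begin{equation}\label{N}
\|\mathcal N\|_{L^{p'}}\le C\eps^\vartheta\sum_{l\ge0}\Big(\sqrt{l+1}\,2^{-l(\frac12-\frac1q)}+2^{-l(\gamma-\frac12)}\Big)+C\eps^{\vartheta+\kappa}\log^{3/2}(2/\eps)\le C\eps^\vartheta .
\end{equation}
For every $\Psi\in C^\gamma$,
\begin{equation}\label{sew}
\sup_t\Big|\int_0^t\Psi\,\d R^\eps\Big|\le\|\Psi\|_\gamma\,\mathcal N .
\end{equation}
Indeed, for a dyadic interval $K$, comparing the Riemann sums of consecutive levels gives
\[
\Big|\int_K\Psi\,\d R^\eps\Big|\le\|\Psi\|_\infty|R^\eps_K|+[\Psi]_\gamma\sum_l2^{-l\gamma}\sum_{J\in\mathcal D_l,\,J\subset K}|R^\eps_J| .
\]
For dyadic $t$, the interval $[0,t]$ is a union of non-overlapping dyadic intervals of distinct lengths. Summing over them proves \eqref{sew}.

\para{Step 4: Conclusion.}
By \eqref{resid}, the difference $\Delta=X^\eps-\bar X$ solves the linear equation $\d\Delta=\d\mathcal M\,\Delta+\d R^\eps$ with $\Delta_0=0$, where
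\[
\d\mathcal M=\int_0^1\Big(\nabla\bar b(\bar X+\theta\Delta)\,\d t+\sum_l\nabla\bar g_l(\bar X+\theta\Delta)\,\d B^l\Big)\d\theta .
\]
Hence $\Delta_t=\Phi_t\int_0^t\Phi_s^{-1}\d R^\eps_s$, where $\d\Phi=\d\mathcal M\,\Phi$ and $\Phi_0=I$.

Put $\Lambda=1+[B]_\gamma+[X^\eps]_\gamma$. Suppose that $|J|^\gamma\Lambda\le c$, with $c$ small. Lemma \ref{lem-young} gives $[\bar X]_{\gamma;J}\le C\Lambda$, and then \eqref{young} gives $[\mathcal M]_{\gamma;J}\le C\Lambda$. By \eqref{young} again, the norms of $\Phi$ and $\Phi^{-1}$ grow at most by a fixed factor over $J$. Since $C\Lambda^{1/\gamma}$ such intervals cover $[0,1]$,
\[
\|\Phi\|_\gamma+\|\Phi^{-1}\|_\gamma\le C\exp(C\Lambda^{1/\gamma}).
\]
By \eqref{sew}, $\sup_t|\Delta_t|\le C\exp(C\Lambda^{1/\gamma})\,\mathcal N$. The exponential has bounded moments of all orders, by \eqref{unif} and Fernique's theorem. H\"older's inequality and \eqref{N}, with $p<p'<1/H$, finish the proof. \qed

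\appendix
\section{}
\para{The Proof of Proposition \ref{prop-ex}:}
Let $\mathsf s\in C_b^\infty(\R)$ be odd and non-decreasing, with $\mathsf s(u)=u$ for $|u|\le1$. Choose positive integers $j,k$ such that $\kappa=j/k$ satisfies
\[
1-\frac1{2H}<\kappa<\frac H{1+H}.
\]
This is possible because $H<1$. Let $L$ be a large odd integer. Take $d=2$ and $m=1$, write $y=(a,v,w)$ and $z=x^1-v$, and put $b=0$, $g=(1,\mathsf s(w))$ and
\[
F=\Big(-\mathsf s(a)^{2k+1},\ \ \mathsf s(a)^{2j}\mathsf s(z)+\mathsf s(z)^L,\ \ \mathsf s(z)-\mathsf s(a)^{2j}\mathsf s(w)-\mathsf s(w)^L\Big).
\]
For frozen $x$, we see in turn that $a\to0$, $z\to0$ and $w\to0$. So $y^*(x)=(0,x^1,0)$ attracts every trajectory, $\mu^x=\delta_{y^*(x)}$ is the only invariant probability measure, and $\bar g=(1,0)$.

Start from $X_0=0$ and $Y_0=(1,0,0)$. Then $X^{\eps,1}=B$ and $a_t=(1+2kt/\eps)^{-1/(2k)}$. The rate $\ell_t=\eps^{-1}a_t^{2j}$ is deterministic, decreasing and at most $\eps^{-1}$. It is of order $\eps^{\kappa-1}$ on $[\frac12,1]$. If we drop $\mathsf s$ and the $L$th powers, the equations for $z$ and $w$ become linear, with solution
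\[
z^0_t=\int_0^te^{-\int_s^t\ell}\,\d B_s,\qquad
w^0_t=\frac1\eps\int_0^te^{-\int_s^t\ell}z^0_s\,\d s=\frac1\eps\int_0^t(t-s)e^{-\int_s^t\ell}\,\d B_s .
\]
Integration by parts gives $|z^0|\le C[B]_\gamma\ell_1^{-\gamma}$, and so $|w^0|\le C[B]_\gamma\eps^{-1}\ell_1^{-1-\gamma}$. Thus
\[
|z^0|+|w^0|\le C[B]_\gamma\eps^{2\eta},\qquad2\eta=(1-\kappa)(1+\gamma)-1 .
\]
The upper bound on $\kappa$ makes $\eta$ positive when $\gamma$ is close to $H$.

As long as $|z|,|w|\le\eps^\eta$, the function $\mathsf s$ acts as the identity, and comparison with the linear equations gives
\[
|z-z^0|+|w-w^0|+|\dot w-\dot w^0|\le C\eps^{\eta L-3}.
\]
Choose $L$ with $\eta L-3>2\eta$. By continuity, almost surely these bounds hold on all of $[0,1]$ for small $\eps$. Hence $X^{\eps,2}_1-\Xi^\eps\to0$ almost surely, where $\Xi^\eps=\int_0^1w^0\,\d B$.

The variable $\Xi^\eps$ is the sum of a constant and an element of the second Wiener chaos of $B$. Its mean is
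\[
\E\,\Xi^\eps=\frac{c_H}\eps\int_0^1\!\!\int_0^t(t-s)^{2H-1}e^{-\int_s^t\ell}\,\d s\,\d t\ge c\,\eps^{2H(1-\kappa)-1}.
\]
This tends to infinity by the lower bound on $\kappa$. For Gaussian polynomials of degree two, the Carbery--Wright inequality \cite{CW} states that $\P(|\Xi|\le r\|\Xi\|_{L^2})\le C\sqrt r$. Therefore $|\Xi^\eps|\to\infty$ in probability. \qed

\section{}
\para{The Proof of Lemma \ref{lem-haar}:}
Let $r_n=2^{-n}|J|$, and let $a_n$ be the function obtained by averaging $a$ on each interval of $\mathcal D_n(J)$. Then
\[
\|a_n\|_{L^2(J)}=r_n^{-1/2}\Big(\sum_{K\in\mathcal D_n(J)}\Big|\int_Ka\,\d t\Big|^2\Big)^{1/2},\qquad\|a_0\|_\H=r_0^{H-1}\Big|\int_Ja\,\d t\Big| .
\]
For $n\ge1$, the function $d_n=a_n-a_{n-1}$ has mean zero on each interval of $\mathcal D_{n-1}(J)$. So its primitive $\mathcal Id_n$ satisfies $\|\mathcal Id_n\|_{L^2(\R)}\le2r_n\|d_n\|_{L^2(J)}$. H\"older's inequality in \eqref{Hnorm} gives
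\[
\|d_n\|_\H\le C\|\mathcal Id_n\|_{L^2(\R)}^\vartheta\|d_n\|_{L^2(J)}^{1-\vartheta}\le Cr_n^\vartheta\|a_n\|_{L^2(J)} .
\]
Since $a=a_0+\sum_nd_n$ in $L^2(J)$, and hence in $\H$, the lemma follows. \qed

\para{The Proof of Lemma \ref{lem-wp}:}
Let $S_t=e^{tA}$. The solution of \eqref{frozen} lies in the domain of $(-A)^\beta$ at positive times. By invariance, this domain has full measure under every $\mu^x$. So $S_\cdot Y_0\in C^\beta$ almost surely.

We condition on $(Z_0,B)$ and treat them as deterministic. In this proof, constants may depend on them and on $\eps$, and we take $\eps=1$. For large $p$ and progressively measurable $f,\Gamma$, the factorization method \cite[Chapter 5]{DPZ} gives
\begin{equation}\label{conv}
\E\Big\|\int_0^\cdot S_{\cdot-r}f_r\,\d r+\int_0^\cdot S_{\cdot-r}\Gamma_r\,\d W_r\Big\|_{\beta;[0,t]}^p\le C\int_0^t\E\big[|f_r|^p+|\Gamma_r|_{L_2}^p\big]\d r .
\end{equation}

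Put $w_t=(t,B_t)$, and let $\sigma=((b,g),0)$, a coefficient on $\R^d\times V$. Then
\[
Z^h=(X_0+e^h,\,Y^h)+\int_0^\cdot\sigma(Z^h)\,\d w ,
\]
where $e^h$ is the difference between the Euler sums and the Young integral. Applying \eqref{young} on each cell of the grid, we find
\[
\|e^h\|_{\beta;[0,t]}\le Ch^\delta[Z^h]_{\beta;[0,t]},\qquad\delta=\beta+\gamma-1>0 .
\]
Moreover, $Y^h$ solves the fast equation with an adapted input that differs from $X^h_t$ by at most $Ch^\gamma$. Any solution of \eqref{sys} satisfies the same relations with $h=0$.

For small $h$, Lemma \ref{lem-young} gives $\|Z^h\|_{\beta;[0,t]}\le C(1+\|Y^h\|_{\beta;[0,t]})$. With \eqref{conv} and Gronwall's lemma, this shows that $\E\|Z^h\|_\beta^p$ is bounded for small $h>0$.

Now let $0\le h'\le h$. Let $\1_t$ be the indicator of the event that $\|Z^h\|_{\beta;[0,t]}$ and $\|Z^{h'}\|_{\beta;[0,t]}$ are both at most $M$. It is adapted and non-increasing in $t$. When $\1_t=1$, Lemma \ref{lem-young} gives
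\[
\|Z^h-Z^{h'}\|_{\beta;[0,t]}\le C_M\big(\|Y^h-Y^{h'}\|_{\beta;[0,t]}+h^\delta\big).
\]
Apply \eqref{conv} with the integrands multiplied by $\1_r$, and use the local property of the It\^o integral. The function $\phi(t)=\E[\1_t\|Z^h-Z^{h'}\|_{\beta;[0,t]}^p]$ then satisfies
\[
\phi(t)\le C_Mh^{\delta p}+C_M\int_0^t\phi(r)\,\d r ,
\]
so $\phi(1)\le C_Mh^{\delta p}$. Letting $h\to0$ and then $M\to\infty$, we see that $(Z^h)$ is Cauchy in probability in $C^\beta$, and that every solution equals its limit. By \eqref{young} and \eqref{conv}, the limit is a solution. Integrating over $(Z_0,B)$ completes the proof. \qed

\end{document}
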